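\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathptmx}
\usepackage[colorlinks=true]{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem*{thmm}{Theorem}
\theoremstyle{definition}
\newtheorem{ex}[lem]{Example}
\newtheorem{rem}[lem]{Remark}
\newtheorem{dfn}[lem]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\sr}{sr}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Um}{Um}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Zb}{\overline{\mathbb Z}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
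\newcommand{\fm}{\mathfrak m}
\newcommand{\wt}{\widetilde}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Stable rank and algebraic integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A theorem of Grunewald, Mennicke and Vaserstein~\cite{GMV} says that
the ring $\Z[x]$ has stable rank three. In this paper the stable rank
is determined for all finitely generated commutative rings of Krull
dimension two. For a domain it equals three if there is a homomorphism
to the ring of all algebraic integers, and it equals two otherwise.
As an application, the stable rank is read off from the algebraic
numbers contained in the normalization.
\end{abstract}

\maketitle

\section{Introduction}

In the 60's Bass~\cite{B} introduced the stable range conditions in
order to control stabilization in algebraic $K$-theory. He proved that
the stable rank $\sr(A)$ of a commutative Noetherian ring of dimension
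$d$ is at most $d+1$, and Vaserstein~\cite{V} showed that real
polynomial rings attain this bound.

For finitely generated rings the bound can usually be lowered. The
results of Vaserstein and Suslin~\cite[\S\S17, 18]{VS} give
$\sr(A)\leq d$ if $d\geq 3$, and also if $d=2$ and $A$ is an algebra
over a finite field. Arithmetic surfaces are an exception: Grunewald,
Mennicke and Vaserstein~\cite{GMV} proved that $\sr(\Z[x])=3$ (see also
Guyot~\cite{G}). This leaves the problem of deciding which finitely
generated rings of dimension two have stable rank two and which have
stable rank three. We know of no earlier general criterion. Here the
problem is solved completely, with no assumption on the singularities
or on the genus of the generic fibre.

In Section~\ref{lifting} we recall how the problem reduces to domains
and to surjectivity of the maps $SL_2(A)\to SL_2(A/I)$. A sufficient
condition for surjectivity is obtained in Section~\ref{sympl}. We
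stabilize a matrix to the symplectic group $Sp_4$, lift it there, and
destabilize the lift. Symplectic stabilization of this kind goes back
to Vaserstein and Suslin~\cite{VS}. The arithmetic input is the solution
of the congruence subgroup problem by Bass, Milnor and Serre~\cite{BMS}.

The obstruction to surjectivity is the one found in~\cite{GMV}: an
order in a totally imaginary number field can have non-trivial $SK_1$.
For $\Z[x]$ a single such quotient is enough, because $SK_1(\Z[x])=0$.
For a general arithmetic surface we have no such description of
$SK_1(A)$, and suitable quotients of $A$ have to be found as well.
In Section~\ref{orders} we construct a supply of orders lying in any
given neighbourhood of the zero section of $\mathbb A^1_{\Z}$. In
Section~\ref{main} we use one integral point of $A$ to map $A$ into a
finite flat cover of such a neighbourhood. The transfer of this cover
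then bounds the image of $SK_1(A)$, and we arrive at the main result.
We write $\Zb$ for the ring of all algebraic integers.

\begin{thmm}[Classification]
Let $A$ be a finitely generated domain of Krull dimension two.
\begin{itemize}
\item[$(1)$] If there is no ring homomorphism $A\to\Zb$, then
$\sr(A)=2$, and $SL_n(A)\to SL_n(A/I)$ is surjective for all $n$ and
all ideals $I$.
\item[$(2)$] If there is a ring homomorphism $A\to\Zb$, then
$\sr(A)=3$, and every finite abelian group embeds in the cokernel of
$SK_1(A)\to SK_1(A/I)$ for some ideal $I$.
\end{itemize}
\end{thmm}

Applications are collected in Section~\ref{constants}. Together with
Rumely's local-global principle~\cite{R}, the theorem shows that
$\sr(A)=3$ if and only if $A$ has characteristic zero and every
algebraic number in its normalization is an algebraic integer. For
instance, $\Z[x,1/g]$ has stable rank three exactly when the polynomial
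$g$ is primitive. It also follows that the stable rank of a finitely
generated ring of dimension at most two can be computed from a
presentation.

All rings in the paper are commutative and unital. ``Finitely
generated'' means finitely generated as a $\Z$-algebra, and
``dimension'' means Krull dimension. The normalization $\wt A$ of a
reduced finitely generated ring $A$ is a finite $A$-module. We write
$E_n(A)$ for the elementary subgroup of $SL_n(A)$, and $SL_n(A,I)$,
$Sp_4(A,I)$ for the kernels of reduction modulo $I$. Stable groups are
written without the index $n$. Thus $SK_1(A)=SL(A)/E(A)$ and
$SK_1(A,I)=SL(A,I)/E(A,I)$, where $E(A,I)$ is the normal subgroup of
$E(A)$ generated by the elementary matrices $e_{ij}(a)$, $a\in I$.
The $K$-groups are written additively.

\section{Stable rank and lifting of matrices}\label{lifting}

The material of this section is standard (cf.~\cite{B,EO,V}). Short
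proofs are included for completeness.

\begin{dfn}
A row $(a_1,\ldots,a_n)$ over a ring $A$ is {\it unimodular\/} if its
entries generate the unit ideal. The set of such rows is denoted by
$\Um_n(A)$. A unimodular row $(a_1,\ldots,a_n,f)$ is {\it reducible\/}
if $(a_1+c_1f,\ldots,a_n+c_nf)$ is unimodular for some $c_i\in A$.
The {\it stable rank\/} $\sr(A)$ is the least $n\geq 1$ such that all
unimodular rows of length $n+1$ are reducible. All longer unimodular
rows are then reducible too~\cite{V}.
\end{dfn}

Besides the bound $\sr(A)\leq\dim A+1$ for Noetherian rings, we use
surjective stability~\cite{B} in two cases. If $\sr(B)=1$, then
$SL_2(B)=E_2(B)$. If $\sr(B)\leq 2$ and $n\geq 2$, then $SL_n(B)$ is
generated by $SL_2(B)$ and $E_n(B)$, so that $SL_2(B)\to SK_1(B)$ is
surjective.

\begin{lem}\label{lift}
One has $\sr(A)\leq n$ if and only if $\Um_n(A)\to\Um_n(A/I)$ is
surjective for every ideal $I$. In particular, $\sr(A/I)\leq\sr(A)$.
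Moreover, $\sr(A)\leq 2$ if and only if $SL_2(A)\to SL_2(A/I)$ is
surjective for every ideal $I$.
\end{lem}

\begin{proof}
A row $a\in A^n$ is unimodular modulo $I$ if and only if $(a,f)$ is
unimodular for some $f\in I$. The row $(a,f)$ is reducible if and only
if the class of $a$ modulo $f$ lifts to $\Um_n(A)$. This gives the
first two assertions. For the last one, note that $\Um_2$ is the set
of first rows of matrices in $SL_2$. Two such matrices with the same
first row differ by an elementary matrix, and elementary matrices lift.
\end{proof}

\begin{lem}\label{components}
If $A$ is a non-zero Noetherian ring with minimal primes
$\fp_1,\ldots,\fp_r$, then $\sr(A)=\max_j\sr(A/\fp_j)$.
\end{lem}

\begin{proof}
One inequality is contained in Lemma~\ref{lift}. For the other, suppose
$\sr(A/\fp_j)\leq n$ for all $j$, and let $(a,f)$ be unimodular with
$a\in A^n$. Assume that $a$ is already unimodular modulo each of
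$\fp_1,\ldots,\fp_{j-1}$. Then $(a,h)$ is unimodular for some
$h\in\fp_1\cdots\fp_{j-1}$ (take $h=1$ if $j=1$), and therefore
$(a,fh)$ is unimodular. By adding multiples of $fh$ to the entries of
$a$ we make $a$ unimodular modulo $\fp_j$. This does not change $a$
modulo $f$ or modulo the earlier primes. After $r$ steps $a$ is
unimodular.
\end{proof}

By an {\it arithmetic Dedekind ring\/} we mean the ring of $S$-integers
of a global field, where $S$ is a finite non-empty set of places
containing the archimedean ones. Every normal finitely generated domain
of dimension one is of this form. Such a ring has a finitely generated
unit group and a finite class group.

\begin{lem}\label{two}
A finitely generated ring of positive dimension has stable rank at
least two.
\end{lem}

\begin{proof}
By Lemma~\ref{lift} it is enough to treat a domain $B$ of dimension
one. The group $B^\times\subset\wt B^\times$ is generated by finitely
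many elements, say by $r$. The ring $B$ has infinitely many maximal
ideals $\fm$, all of finite index. Some prime $\ell$ divides the order
of $(B/\fm^2)^\times$ for infinitely many $\fm$. Indeed, one can take
$\ell=2$ in characteristic zero, and $\ell=p$ in characteristic $p$
because $\fm\ne\fm^2$. Let $I$ be the product of the squares of $r+1$
of these maximal ideals. Then $(B/I)^\times$ maps onto
$(\Z/\ell)^{r+1}$, and so $B^\times\to(B/I)^\times$ is not surjective.
Now apply Lemma~\ref{lift} with $n=1$.
\end{proof}

\section{Symplectic groups over arithmetic curves}\label{sympl}

For a ring $A$ we equip $A^4$, with standard basis $e_1,\ldots,e_4$,
with the form
   $$\la x,y\ra=x_1y_2-x_2y_1+x_3y_4-x_4y_3.$$
Its isometry group is $Sp_4(A)$. Put $W=Ae_1\oplus Ae_2$. For
$\alpha\in SL_2(A)$ let $\alpha\perp 1\in Sp_4(A)$ act by $\alpha$ on
$W$ and fix $e_3,e_4$.

\begin{dfn}
For an arbitrary vector $v\in A^4$ and $\lambda\in A$, the {\it
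transvection\/} $\tau(v,\lambda)\in Sp_4(A)$ is the map
$x\mapsto x+\lambda\la v,x\ra v$. Given an ideal $\fq$, let $T(A,\fq)$
be the subgroup generated by all $\tau(v,\lambda)$ with
$\lambda\in\fq$. We set $T(A)=T(A,A)$.
\end{dfn}

Since $\gamma\tau(v,\lambda)\gamma^{-1}=\tau(\gamma v,\lambda)$, the
subgroup $T(A,\fq)$ is normal in $Sp_4(A)$. The vector $v$ is not
required to be unimodular, so $T(A)\to T(A/I)$ is surjective for every
ideal $I$. If $\la u,w\ra=0$, then
   \begin{equation}\label{eichler}
    \tau(u+w,\lambda)\,\tau(u,-\lambda)\,\tau(w,-\lambda)\,x
    =x+\lambda\big(\la u,x\ra w+\la w,x\ra u\big).
   \end{equation}
The root elements of $Sp_4(A)$ with parameter $\lambda$ are the
transvections $\tau(e_i,\lambda)$ and the maps~\eqref{eichler} with
$u\in\{e_3,e_4\}$, $w\in\{e_1,e_2\}$. Let $Ep_4(A,\fq)$ be the normal
subgroup of $Sp_4(A)$ generated by the root elements with parameter in
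$\fq$. We have just seen that
   \begin{equation}\label{incl}
    Ep_4(A,\fq)\subset T(A,\fq)\subset Sp_4(A,\fq).
   \end{equation}
By~\eqref{eichler} the following maps, where $w\in W$ and
$\lambda\in A$, also belong to $T(A)$:
   \begin{align*}
    U(w,\lambda)x&=x+x_3w+(\lambda x_3-\la w,x\ra)e_4,\\
    V(w,\lambda)x&=x+x_4w+(\lambda x_4+\la w,x\ra)e_3.
   \end{align*}
Each $U(w,\lambda)$ fixes $e_4$ and induces the identity on
$e_4^\perp/Ae_4\cong W$.

\begin{lem}\label{transitive}
Suppose $\sr(A)\leq 3$. Let $I$ be an ideal and let $v\in A^4$ be a
unimodular vector congruent to $e_4$ modulo $I$. Then $\gamma v=e_4$
for some product $\gamma$ of maps $U(w,\lambda)$ with arbitrary
$w,\lambda$ and maps $V(w,\lambda)$ with $w\in IW$, $\lambda\in I$.
\end{lem}

\begin{proof}
All the maps allowed preserve the congruence $v\equiv e_4$. Write
$v=(v',v_3,v_4)$ with $v'\in W$. As $\sr(A)\leq 3$, there are
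$w,\lambda$ such that $(v'+v_3w,\,v_4+\lambda v_3)$ is unimodular.
The element $\la w,v\ra=\la w,v'+v_3w\ra$ lies in the ideal generated
by the coordinates of $v'+v_3w$. After applying $U(w,\lambda)$ we may
therefore assume that $(v_1,v_2,v_4)$ is unimodular.

The element $1-v_3-v_4\in I$ can now be written as
$\lambda v_4+\la w,v\ra$ with $\lambda\in I$ and $w\in IW$. After
applying $V(w,\lambda)$ we have $v_3+v_4=1$, and after applying
$U(0,1)$ we have $v_4=1$. Finally, $V(-v',-v_3)$ takes $v$ to $e_4$.
\end{proof}

\begin{cor}\label{finite}
If $A$ is a finite ring, then $Sp_4(A)=T(A)$.
\end{cor}

\begin{proof}
Let $\varepsilon\in Sp_4(A)$. By Lemma~\ref{transitive} with $I=A$ we
may assume that $\varepsilon e_4=e_4$. Then
$\varepsilon e_3=(x',1,x_4)$, because $\la\varepsilon e_3,e_4\ra=1$.
The product $U(-x',-x_4)\varepsilon$ fixes $e_3$ and $e_4$, so it
equals $\beta\perp 1$ with $\beta\in SL_2(A)=E_2(A)$. Such a matrix is
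a product of transvections along $e_1$ and $e_2$.
\end{proof}

\begin{cor}\label{destab}
Suppose $\sr(A)\leq 3$ and $\alpha\in SL_2(A/I)$. If
$\alpha\perp 1\in T(A/I)$, then $\alpha$ lifts to $SL_2(A)$.
\end{cor}

\begin{proof}
Lift $\alpha\perp 1$ to $\varepsilon\in T(A)$, and let $\gamma$ be
given by Lemma~\ref{transitive} for $v=\varepsilon e_4$. The isometry
$\gamma\varepsilon$ fixes $e_4$, so it induces an isometry of
$e_4^\perp/Ae_4\cong W$, that is, an element $\beta\in SL_2(A)$.
Modulo $I$ the map $\gamma$ is a product of maps $U(w,\lambda)$, which
act trivially on this subquotient. Hence $\beta$ reduces to $\alpha$.
\end{proof}

The facts we need about congruence subgroups are contained
in~\cite[3.6, 4.1, 4.3, 12.4, 12.5]{BMS}.

\begin{thm}[Bass--Milnor--Serre]\label{bms}
Let $\cO$ be an arithmetic Dedekind ring and $\fq$ a non-zero ideal.
\begin{itemize}
\item[$(1)$] $SK_1(\cO,\fq)=0$ unless $\cO$ is the ring of integers of
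a totally imaginary number field.
\item[$(2)$] If $\cO$ is the ring of integers of a totally imaginary
number field with exactly $\mu$ roots of unity, then $SK_1(\cO,\fq)$ is
cyclic of order $\prod_{p\mid\mu}p^{j_p}$. Here $j_p$ is the integer in
$[0,\ord_p\mu]$ nearest to
   $$\min_{\fp\mid p}\left\lfloor\frac{\ord_\fp\fq}{\ord_\fp p}-\frac1{p-1}\right\rfloor.$$
\item[$(3)$] The map $SL_2(\cO,\fq')\to SK_1(\cO,\fq)$ is surjective
for every non-zero ideal $\fq'\subset\fq$.
\item[$(4)$] $Sp_4(\cO,\fq)/Ep_4(\cO,\fq)\cong SK_1(\cO,\fq)$.
\end{itemize}
\end{thm}

The next statement carries this over to curves which may be singular or
reducible.

\begin{prop}\label{curves}
Let $B$ be a reduced finitely generated ring of dimension at most one.
Then $Sp_4(B)/T(B)$ is a finite group. It is trivial if there is no
ring homomorphism $B\to\Zb$.
\end{prop}

\begin{proof}
The normalization $\wt B$ is a finite product of rings $\cO_i$, each of
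which is a finite field or an arithmetic Dedekind ring. Choose $s\in B$
which is non-zero in every $\cO_i$ and satisfies $s\wt B\subset B$.
Then $\fq=s^3\wt B$ is an ideal of finite index in both $B$ and
$\wt B$, and $Sp_4(B,\fq)=Sp_4(\wt B,\fq)$. By Corollary~\ref{finite}
the group $T(B)$ maps onto $Sp_4(B/\fq)$, whence
   $$Sp_4(B)=T(B)\cdot Sp_4(\wt B,\fq).$$
For $v\in\wt B^4$ and $c\in\wt B$ we have
$\tau(v,s^3c)=\tau(sv,sc)$, with $sv\in B^4$ and $sc\in B$. Thus
$T(\wt B,\fq)\subset T(B)$, and $Sp_4(B)/T(B)$ is a quotient of
   $$Sp_4(\wt B,\fq)/T(\wt B,\fq)=\prod_i Sp_4(\cO_i,s^3\cO_i)/T(\cO_i,s^3\cO_i).$$
If $\cO_i$ is a finite field, the $i$th factor is trivial by
Corollary~\ref{finite}. Otherwise~\eqref{incl} and Theorem~\ref{bms}
show that it is finite, and that it can be non-trivial only if $\cO_i$
is the ring of integers of a number field. In that case $B$ maps
to $\Zb$.
\end{proof}

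\begin{cor}\label{index}
Let $A$ be a finitely generated domain of dimension two and $I$ a
non-zero ideal. Then the image of $SL_2(A)$ has finite index in
$SL_2(A/I)$, and the cokernel of $SK_1(A)\to SK_1(A/I)$ is finite. If
there is no ring homomorphism $A/I\to\Zb$, then
$SL_2(A)\to SL_2(A/I)$ is surjective.
\end{cor}

\begin{proof}
We have $\sr(A)\leq 3$, and $B=A/\sqrt I$ satisfies the hypotheses of
Proposition~\ref{curves}. Let $\alpha$ lie in the kernel of the
homomorphism
   $$SL_2(A/I)\to Sp_4(B)/T(B),\qquad\alpha\mapsto\alpha\perp 1.$$
By Corollary~\ref{destab} there is $\beta\in SL_2(A)$ having the same
image in $SL_2(B)$ as $\alpha$. The matrix
$\beta^{-1}\alpha\in SL_2(A/I)$ is the identity modulo nilpotent
elements. Its diagonal entries are thus units, so it is a product of
elementary matrices and lifts to $SL_2(A)$. Therefore the whole kernel
lifts, and both assertions about $SL_2$ follow from
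Proposition~\ref{curves}. The assertion about $SK_1$ holds because
$\sr(A/I)\leq 2$, so that $SL_2(A/I)$ maps onto $SK_1(A/I)$.
\end{proof}

\section{Orders with large $SK_1$}\label{orders}

In this section $g\in\Z[t]$ is a polynomial with $g(0)=1$, and
   $$\Lambda=\Z[t,1/g].$$
We show that $SK_1(\Lambda)$ is finite, whereas $\Lambda$ has quotients
whose $SK_1$ contains elements of arbitrarily large order. Recall that
the decomposition $K_1(R)=R^\times\oplus SK_1(R)$ is natural in the
ring $R$.

\begin{lem}\label{lambda}
The rank map $K_0(\Lambda)\to\Z$ is an isomorphism, and $SK_1(\Lambda)$
is finite.
\end{lem}

\begin{proof}
The rings $\Z[t]$ and $\Lambda$ are regular. By~\cite{Q} there is an
exact localization sequence
   $$K_1(\Z[t])\to K_1(\Lambda)\to G_0(\Z[t]/(g))\to K_0(\Z[t])\to K_0(\Lambda)\to 0,$$
in which $K_0(\Z[t])=\Z$ and $K_1(\Z[t])=\{\pm1\}$. This proves the
first assertion.

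Let $g_1,\ldots,g_r$ be the irreducible factors of $g$, taken up to
sign and without repetition. The group $G_0(\Z[t]/(g))$ is generated by
the classes of the one-dimensional domains $S_i=\Z[t]/(g_i)$ and of
their residue fields at maximal ideals. We check that, for $S=S_i$, the
residue fields generate a finite subgroup of $G_0(S)$. The
corresponding subgroup of $G_0(\wt S)$ is the class group of $\wt S$,
which is finite. Its image in $G_0(S)$ contains $[S/\fm]$ whenever
$S_\fm$ is normal, and it contains a positive multiple of $[S/\fm]$ for
each of the finitely many remaining $\fm$. This gives the required
finiteness.

Consequently $K_1(\Lambda)$ is finitely generated of rank at most $r$.
Its summand $\Lambda^\times$ already has rank $r$, so $SK_1(\Lambda)$
is finite.
\end{proof}

\begin{lem}\label{kappa}
Let $\cO$ be the ring of integers of a number field, $N$ a positive
integer, and $R$ a subring of $\Z+N\cO$. There is a homomorphism
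   $$\kappa:SK_1(R)\to SK_1(\cO,N\cO)$$
which takes the class of each matrix in $SL(R)\cap SL(\cO,N\cO)$ to the
class of the same matrix.
\end{lem}

\begin{proof}
We may assume that $R=\Z+N\cO$. Since $R/N\cO=\Z/N$ and $E(\Z)$ maps
onto $SL(\Z/N)$, every element of $SL(R)$ has the form
$\varepsilon\beta$ with $\varepsilon\in E(\Z)$ and
$\beta\in SL(\cO,N\cO)$. Set $\kappa(\varepsilon\beta)=[\beta]$. This
is well defined, because Theorem~\ref{bms}(1) gives
   $$E(\Z)\cap SL(\cO,N\cO)=SL(\Z,N\Z)=E(\Z,N\Z)\subset E(\cO,N\cO).$$
It is a homomorphism, because $E(\cO)$ acts trivially on
$SK_1(\cO,N\cO)$ by the relative Whitehead lemma~\cite{B}. It vanishes
on the generators $e_{ij}(a+Nb)=e_{ij}(a)e_{ij}(Nb)$ of $E(R)$, where
$a\in\Z$ and $b\in\cO$.
\end{proof}

\begin{prop}\label{theta}
Let $M\geq 3$ be an integer and $N$ a positive multiple of $M^2$. There
is an algebraic integer $\theta$ with the following properties, where
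$R=\Z[\theta]$:
\begin{itemize}
\item[$(1)$] $\theta/N$ is a unit of $\Zb$;
\item[$(2)$] $g(\theta)$ is a unit of $R$, so that $t\mapsto\theta$
defines a surjection $\Lambda\to R$;
\item[$(3)$] for every integer $h\geq 1$ there is a matrix
$\alpha\in SL_2(R,hR)$ such that every integer annihilating
$[\alpha]\in SK_1(R)$ is divisible by $M$.
\end{itemize}
\end{prop}

\begin{proof}
Choose a primitive $M$th root of unity $\zeta$ and an integer
$n>\deg g$. Let $\theta$ be a solution of
   $$\theta^n=\zeta N^ng(\theta).$$
This equation is monic over $\Z[\zeta]$, hence $\theta\in\Zb$. A
maximal ideal of $\Zb$ containing $g(\theta)$ would contain $\theta$,
and so it would contain $g(0)=1$. Thus $g(\theta)$ is a unit of $\Zb$.
It is then a unit of $R$, since $\Zb$ is integral over $R$. The
equality $(\theta/N)^n=\zeta g(\theta)$ shows that $\theta/N$ is a unit
of $\Zb$ as well. We have proved (1) and (2).

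The same equality shows that $\zeta\in\Q(\theta)$. In particular, this
field is totally imaginary. Let $\cO$ be its ring of integers. By (1)
we have $R\subset\Z+N\cO$. If $p$ is a prime with $a=\ord_pM\geq 1$,
then $p^a$ divides the number of roots of unity in $\cO$, and
   $$\left\lfloor\ord_pN-\frac1{p-1}\right\rfloor\geq 2a-1\geq a.$$
By Theorem~\ref{bms}(2) the group $SK_1(\cO,N\cO)$ is cyclic of order
divisible by $M$.

Choose an integer $f\geq 1$ with $f\cO\subset R$. By
Theorem~\ref{bms}(3) a generator of $SK_1(\cO,N\cO)$ is represented by
a matrix $\alpha\in SL_2(\cO,hfN\cO)$. As $hfN\cO\subset hR$, this
matrix belongs to $SL_2(R,hR)$. The homomorphism $\kappa$ of
Lemma~\ref{kappa} takes $[\alpha]\in SK_1(R)$ to the chosen generator,
which proves (3).
\end{proof}

\section{The classification theorem}\label{main}

We now return to arithmetic surfaces.

\begin{thm}[Classification]\label{class}
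Let $A$ be a finitely generated domain of dimension two.
\begin{itemize}
\item[$(1)$] If there is no ring homomorphism $A\to\Zb$, then
$\sr(A)=2$, and $SL_n(A)\to SL_n(A/I)$ is surjective for all $n$ and
all ideals $I$.
\item[$(2)$] If there is a ring homomorphism $A\to\Zb$, then
$\sr(A)=3$, and every finite abelian group embeds in the cokernel of
$SK_1(A)\to SK_1(A/I)$ for some ideal $I$.
\end{itemize}
\end{thm}

Before the proof we establish a geometric statement linking $A$ to the
rings of Section~\ref{orders}. It rests on the classical fact that a
multiple of a horizontal divisor on a regular proper arithmetic surface
moves without base points. We refer to Moret-Bailly~\cite{MB} for this
circle of ideas, and to~\cite{CMPT,GLL} for related constructions of
finite morphisms over $\Z$.

\begin{prop}\label{cover}
Let $A$ be a finitely generated domain of dimension two admitting a
homomorphism $\varphi:A\to\Zb$. Then there are an element
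$t\in\Frac A$ transcendental over $\Q$, a polynomial $g\in\Z[t]$ with
$g(0)=1$, and a subring $C\subset\Frac A$ containing both $A$ and
$\Lambda=\Z[t,1/g]$, such that $C$ is a finitely generated projective
$\Lambda$-module.
\end{prop}

\begin{proof}
The ring $A$ has characteristic zero, and $\varphi(A)$ is an order in a
number field. Put $X=\spec A$ and $P=\spec\varphi(A)$. Embed $X$ as a
dense open subscheme of an integral projective $\Z$-scheme
$\overline X$. Since $P$ is finite over $\Z$, it is closed in
$\overline X$. By Lipman's resolution of singularities for excellent
surfaces~\cite{L}, there is a proper birational morphism
$\pi:Y\to\overline X$ with $Y$ regular and integral.

Choose a closed point of the curve $Y_\Q$ above the generic point of
$P$, and let $D$ be its reduced closure in $Y$. Then $D$ is an
effective Cartier divisor and $\pi(D)=P\subset X$. The scheme $D$ is
proper and quasi-finite over $\Z$, so it is the spectrum of an order in
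a number field. In particular, $D$ is affine and its Picard group is
finite.

Let $\cL=\cO_Y(D)$. Because $D$ is affine, we have exact sequences
   $$H^0(Y,\cL^n)\to H^0(D,\cL^n|_D)\to H^1(Y,\cL^{n-1})\to H^1(Y,\cL^n)\to 0.$$
The groups $H^1(Y,\cL^n)$, $n\geq 0$, are thus successive quotients of
the finitely generated abelian group $H^1(Y,\cO_Y)$. For large $n$ the
maps between them are isomorphisms, and then the first arrow above is
surjective. Take such an $n\geq 1$ for which $\cL^n|_D$ is trivial, and
lift a generator of $\cL^n|_D$ to a section
$\sigma\in H^0(Y,\cL^n)$. Let $\sigma_0$ be the canonical section of
$\cL^n$, whose divisor is $nD$. These two sections have no common zero,
so $t=\sigma_0/\sigma$ defines a proper morphism
   $$\rho:Y\to\mathbb P^1_\Z.$$
The preimage of the zero section is $D$ as a set. The function $t$ is
non-zero and has a zero on $Y_\Q$, hence it is transcendental
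over $\Q$.

The closed set $Y\setminus\pi^{-1}(X)$ does not meet $D$. Its image
under $\rho$ is therefore a closed set $Z$ which does not meet the zero
section. The ideal of $Z\cap\mathbb A^1_\Z$ in $\Z[t]$ is comaximal
with $(t)$, so it contains a polynomial $g$ with $g(0)=1$. Put
$\Lambda=\Z[t,1/g]$ and
   $$C=\Gamma\big(\rho^{-1}(\spec\Lambda),\cO_Y\big)\subset\Frac A.$$
As $\rho^{-1}(\spec\Lambda)\subset\pi^{-1}(X)$, the ring $C$ contains
$A$. It is finite over $\Lambda$ since $\rho$ is proper, and it is
normal since $Y$ is. Thus $C$ is the integral closure of the normal
Noetherian domain $\Lambda$ in a finite extension of its fraction
field, and so it is a reflexive $\Lambda$-module. A finitely generated
reflexive module over a regular ring of dimension two is projective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{class}]
By Lemma~\ref{two} and the bound of Bass, $\sr(A)$ is $2$ or $3$.

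(1). No quotient of $A$ maps to $\Zb$. By Corollary~\ref{index} the map
$SL_2(A)\to SL_2(A/I)$ is surjective for every ideal $I$, the case
$I=0$ being trivial. Lemma~\ref{lift} gives $\sr(A)=2$. For $n\geq 2$
the group $SL_n(A/I)$ is then generated by $SL_2(A/I)$ and $E_n(A/I)$,
and both subgroups lift to $SL_n(A)$.

(2). Fix integers $m,k\geq 1$. We construct an ideal $I$ such that
$(\Z/m)^k$ embeds in the cokernel of $SK_1(A)\to SK_1(A/I)$.

Let $\Lambda\subset C$ be as in Proposition~\ref{cover}. Denote by $d$
the rank of $C$ over $\Lambda$ and by $e$ the order of $SK_1(\Lambda)$,
which is finite by Lemma~\ref{lambda}. Put $M=3mde$. Since $C$ is a
finitely generated subring of $\Frac A$, there is a non-zero $s\in A$
with $C\subset A[1/s]$. Let $\nu\in\Lambda$ be the determinant of
multiplication by $s$ on $C$. It is non-zero because $C$ is a domain.

Proposition~\ref{theta} gives an algebraic integer $\theta$ for each
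positive multiple $N$ of $M^2$. By property (1) there, different values
of $N$ give numbers which are not conjugate over $\Q$. We can therefore
pick pairwise non-conjugate $\theta_1,\ldots,\theta_k$ among them with
$\nu(\theta_j)\ne 0$ for all $j$. Set
   $$R_j=\Z[\theta_j],\qquad C_j=C\otimes_\Lambda R_j,\qquad C'=C_1\times\cdots\times C_k.$$
Each $C_j$ is projective of rank $d$ over $R_j$, so $C'$ is a free
abelian group of finite rank. Let $B=A/I$ be the image of $A$ under the
natural map $C\to C'$. The ideal $I$ is non-zero, because $B$ is finite
over $\Z$.

We claim that $B$ has finite index in $C'$. As $\nu(\theta_j)\ne 0$,
the element $s$ is invertible in the finite-dimensional $\Q$-algebra
$C'\otimes\Q$. Its inverse is a polynomial in $s$ with rational
coefficients, so it lies in $B\otimes\Q$. It follows from
$C\subset A[1/s]$ that $B\otimes\Q$ contains the image of $C$. On the
other hand, the $\theta_j$ define distinct maximal ideals of
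$\Lambda\otimes\Q$, so $C\otimes\Q\to C'\otimes\Q$ is surjective by the
Chinese remainder theorem. Hence $B\otimes\Q=C'\otimes\Q$, as claimed.

Choose $h\geq 1$ with $hC'\subset B$, and then choose
$\alpha_j\in SL_2(R_j,hR_j)$ as in Proposition~\ref{theta}(3). Let
$\beta_j\in SL_2(C')$ be the matrix whose $j$th component is the image
of $\alpha_j$ and whose other components are the identity. The entries
of $\beta_j-1$ lie in $hC'$, so that $\beta_j\in SL_2(B)$.

Suppose that $\sum_jn_j[\beta_j]\in SK_1(B)$, where $n_j\in\Z$, is the
image of an element $\xi\in SK_1(A)$. We show that $m$ divides every
$n_j$. Restriction of scalars along the finite projective extensions
$\Lambda\to C$ and $R_j\to C_j$ commutes with base change. It gives a
commutative square
   $$\begin{array}{ccc}
      K_1(C)&\longrightarrow&K_1(C_j)\\[2pt]
      {\scriptstyle\Tr}\big\downarrow&&\big\downarrow{\scriptstyle\Tr}\\[2pt]
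      K_1(\Lambda)&\longrightarrow&K_1(R_j).
     \end{array}$$
The image of $\xi$ in $K_1(C_j)$ comes from $K_1(C)$, and it coincides
with the image of $n_j[\alpha_j]\in K_1(R_j)$. By Lemma~\ref{lambda} we
have $[C]=d$ in $K_0(\Lambda)$, and hence $[C_j]=d$ in $K_0(R_j)$. The
projection formula now shows that the transfer of this element is
$dn_j[\alpha_j]$. Thus $dn_j[\alpha_j]$ lies in the image of
$K_1(\Lambda)$. Projecting to $SK_1$, we find that it lies in the image
of $SK_1(\Lambda)$, and therefore
   $$edn_j[\alpha_j]=0\quad\text{in }SK_1(R_j).$$
By the choice of $\alpha_j$, the number $M=3mde$ divides $edn_j$. So
$m$ divides $n_j$.

Let $H$ be the subgroup of the cokernel of $SK_1(A)\to SK_1(B)$
generated by the classes of $\beta_1,\ldots,\beta_k$. We have shown
that $H$ maps onto $(\Z/m)^k$. The group $H$ is finite by
Corollary~\ref{index}, and every quotient of a finite abelian group is
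isomorphic to a subgroup of it. Hence $(\Z/m)^k$ embeds in $H$. Every
finite abelian group embeds in some $(\Z/m)^k$, so the assertion about
cokernels is proved.

Finally, take $m>1$. Then $\beta_1\in SL_2(B)$ does not lift to
$SL_2(A)$, and Lemma~\ref{lift} gives $\sr(A)=3$.
\end{proof}

Combining the theorem with Lemmas~\ref{components} and~\ref{two} and
the bound of Bass, we obtain the answer for rings which need not be
domains.

\begin{cor}\label{all}
Let $A$ be a non-zero finitely generated ring of dimension at most two.
If $\dim A=0$, then $\sr(A)=1$. If $A$ has a minimal prime $\fp$ such
that $A/\fp$ has dimension two and admits a homomorphism to $\Zb$, then
$\sr(A)=3$. In all other cases $\sr(A)=2$.
\end{cor}

\begin{rem}
Finite generation cannot be weakened to essential finite generation.
The localization of $\Z[x]$ at the multiplicative set $1+x\Z[x]$ is a
two-dimensional domain which maps onto $\Z$. The kernel lies in the
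Jacobson radical, so the stable rank of this domain is $\sr(\Z)=2$.
\end{rem}

\section{On the ring of constants}\label{constants}

To apply Theorem~\ref{class} one has to decide whether a ring has a
point with values in $\Zb$. This is the subject of Rumely's
local-global principle~\cite{R}. We use it in the form given
in~\cite[1.7]{MB}.

\begin{thm}[Rumely, Moret-Bailly]\label{rumely}
Let $K$ be a number field with ring of integers $\cO_K$. Let $X$ be an
irreducible separated scheme of finite type over $\cO_K$ with
geometrically irreducible generic fibre. If $X\to\spec\cO_K$ is
surjective, then $X$ has a $\Zb$-point.
\end{thm}

\begin{dfn}
Let $A$ be a finitely generated domain of characteristic zero. The
elements of $\Frac A$ which are algebraic over $\Q$ form a number field
$K$. We call $\wt A\cap K$ the {\it ring of constants\/} of $A$. It
contains $\cO_K$.
\end{dfn}

\begin{thm}\label{const}
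A finitely generated domain $A$ of dimension two has stable rank three
if and only if it has characteristic zero and its ring of constants
consists of algebraic integers.
\end{thm}

\begin{proof}
Suppose $\sr(A)=3$. By Theorem~\ref{class} there is a homomorphism
$A\to\Zb$, so $A$ has characteristic zero. This homomorphism extends to
$\wt A$, because $\wt A$ is integral over $A$. The extension takes each
constant to a root of its minimal polynomial over $\Q$. Hence every
constant is an algebraic integer.

Conversely, suppose $\wt A\cap K=\cO_K$. The generic fibre of
$\spec\wt A\to\spec\cO_K$ is geometrically irreducible, since $K$ is
algebraically closed in $\Frac A$. Assume that the fibre over a maximal
ideal $\fp$ is empty, that is, $\fp\wt A=\wt A$. Some positive power of
$\fp$ is generated by a single element $c$. Then $c^{-1}$ is a constant
which does not lie in $\cO_K$, a contradiction. So the morphism is
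surjective. Theorem~\ref{rumely} provides a homomorphism
$\wt A\to\Zb$, and $\sr(A)=3$ by Theorem~\ref{class}.
\end{proof}

\begin{ex}[Polynomial rings]
Let $\cO$ be the ring of $S$-integers of a number field. The rings
$\cO[x]$ and $\cO[x,x^{-1}]$ have ring of constants $\cO$. Their stable
rank is three if $S$ contains no finite place, and two otherwise. In
particular, $\Z[i,(2+i)^{-1}][x]$ has stable rank two, although no
rational prime is invertible in it.
\end{ex}

\begin{ex}[Open subsets of the affine line]
Let $g\in\Z[x]$ be non-zero, and let $c$ be the greatest common divisor
of its coefficients. The ring of constants of $\Z[x,1/g]$ is $\Z[1/c]$.
Thus $\sr(\Z[x,1/g])=3$ if $c=1$, and $\sr(\Z[x,1/g])=2$ otherwise.
\end{ex}

\begin{ex}[Plane curves]
Let $F\in\Z[x,y]$ be primitive and irreducible over $\overline\Q$, and
put $A=\Z[x,y]/(F)$. Here $K=\Q$. A prime $p$ is invertible in $\wt A$
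if and only if it is invertible in $A$, and this happens if and only if
$F$ is constant modulo $p$. Therefore $\sr(A)=3$ if the coefficients of
$F-F(0,0)$ have greatest common divisor one, and $\sr(A)=2$ otherwise.
For instance, the affine coordinate ring of every Weierstrass equation
over $\Z$ has stable rank three.
\end{ex}

\begin{cor}
There is an algorithm which computes the stable rank of a ring of
dimension at most two from a presentation
$\Z[x_1,\ldots,x_n]/(f_1,\ldots,f_r)$.
\end{cor}

\begin{proof}
The minimal primes of such a ring and the dimensions of the
corresponding quotients are computable~\cite{GTZ}. By~\cite{R} it is
decidable whether a finite system of polynomial equations over $\Z$ has
a solution in $\Zb$. It remains to apply Corollary~\ref{all}.
\end{proof}

\end{document}
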